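\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\AM}{\mathsf{AM}}
\newcommand{\coAM}{\mathsf{coAM}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{Certificates for equivalence and inequivalence of tensors\\
over algebraically closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
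\maketitle

\begin{abstract}
Futorny, Grochow, and Sergeichuk showed that equivalence of
three-dimensional arrays is universal among classification problems for
systems of tensors of order at most 3. We prove, without unproved
hypotheses, that deciding this equivalence over $\C$ is in
$\AM\cap\coAM$, and that over the algebraic closure of a finite field it
is in $\NP\cap\coAM$. So neither problem is $\NP$-hard unless the
polynomial hierarchy collapses. The same bounds hold for the orbit problem
of every explicitly given connected linear algebraic group. They cover
isomorphism of algebras, equivalence of polynomials, and both SLOCC and
local unitary equivalence of quantum states. The obstacle is that every
equivalence between two systems may need a field extension of exponential
degree. We show that over a finite field it can be replaced by polynomially
many steps, each made of a diagonal matrix and two matrices over an
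extension of polynomial degree.
\end{abstract}

\section{Introduction and main result}\label{s1}

We prove that
\begin{equation}\label{main}
\parbox[c]{0.8\textwidth}{equivalence of three-dimensional arrays over
$\C$ is in $\AM\cap\coAM$, and their equivalence over the algebraic
closure of a finite field is in $\NP\cap\coAM$.}
\end{equation}
Here $x,y\in K^{n_1}\otimes K^{n_2}\otimes K^{n_3}$ are \emph{equivalent
over $K$} if $y=(S_1\otimes S_2\otimes S_3)x$ with
$S_i\in\GL_{n_i}(K)$. The entries of the given arrays are algebraic numbers
in the first case and elements of a finite field in the second. A problem
is in $\AM$ if a prover, Merlin, can convince a randomized polynomial-time
verifier, Arthur, of every positive answer in a constant number of rounds
with public coins, and is unlikely to convince him of a false one
\cite{BM}. It is in $\coAM$ if the same holds for negative answers. A
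language in $\AM\cap\coAM$ is not $\NP$-hard unless the polynomial
hierarchy collapses to its second level \cite{BHZ}.

Futorny, Grochow, and Sergeichuk \cite{FGS} proved that, over every field,
the classification of these arrays contains the classification of each
system of tensors of order at most 3. Grochow and Qiao \cite{GQ} extended
this to higher orders and developed the resulting complexity class. Over
$\C$, the problem is that of SLOCC equivalence of tripartite quantum states
\cite{DVC}. It is natural to ask whether so universal a problem is
$\NP$-hard, as are many problems about tensors \cite{HL}, including orbit
closure containment \cite{BILPS}. The statement \eqref{main} answers this
question. It puts the problem in the class $\AM\cap\coAM$ that contains
graph isomorphism \cite{GMW,GS}, which is one of its special cases
\cite{GQ}.

The proof applies to the orbits of every explicitly given connected linear
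algebraic group; see Theorem \ref{t1}. It does not give a polynomial-time
algorithm. It also leaves open the complexity of equivalence over
$\mathbb R$ and over $\Q$, and of orbit closure intersection.

\subsection{Wild problems and field extensions}\label{s11}

Over a finite field $\F_q$ itself, equivalence of arrays is in
$\NP\cap\coAM$ by standard arguments (see \cite{GQ}): the matrices $S_i$
are a short certificate, and the orbits are finite sets whose sizes can be
estimated. Qiao and Zhang have recently decided it in time
$q^{O(n_1+n_2+n_3)}$; see the account in \cite{ZWZ}. Passing to the
algebraic closure changes nothing for wild matrix problems, but it changes
a great deal for tensors.

\begin{example}
If two matrix pairs over a field are simultaneously similar over an
extension, then they are similar over the field itself (the
Noether--Deuring theorem). The stabilizer of a pair is the group of units
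of an algebra, and so it is connected.
\end{example}

\begin{example}\label{e2}
Take one-dimensional spaces $V_1,\dots,V_r$, bilinear maps
$V_i\times V_i\to V_{i+1}$ for $i<r$, and a bilinear form on $V_r$. In the
system $x$, all of them are given by $1$. The system $y$ differs in that
the form is given by $c$. An isomorphism from $x$ to $y$ is a sequence of
scalars with $t_{i+1}=t_i^2$ and $ct_r^2=1$. If $c=2\in\Q$, or if $c$ is
a nonsquare in $\F_q$ and $q\equiv1\pmod 4$, then $t_1$ has degree $2^r$
over the ground field.
\end{example}

\begin{example}\label{e3}
Let $\ell_1,\dots,\ell_r$ be the first $r$ primes and let
$s=\ell_1+\dots+\ell_r$. The $s$-dimensional algebras $\F_q^{\,s}$ and
$\F_{q^{\ell_1}}\times\dots\times\F_{q^{\ell_r}}$ become isomorphic over
$\F_{q^e}$ only if $\ell_1\cdots\ell_r$ divides $e$. This product grows
faster than every polynomial in $s$.
\end{example}

So an equivalence is in general too long to write down. Moreover,
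inequivalence over a field of manageable size does not imply inequivalence
over its closure. To our knowledge, the best previous upper bounds for the
problems in \eqref{main} are those for arbitrary systems of polynomial
equations. Over $\C$, Koiran's theorem \cite{Koi} gives membership in $\AM$
under the generalized Riemann hypothesis, and gives nothing about $\coAM$.
Without that hypothesis, and in positive characteristic, the bounds are
$\mathsf{PSPACE}$ and, recently, the counting hierarchy \cite{AGS}.

Each of the last two examples has a remedy. In Example \ref{e2}, the
equivalence is diagonal, and its existence can be checked without computing
it. In Example \ref{e3}, the factors can be split one at a time, each over
its own small field. Our main step is to show that these two remedies
always suffice.

Several ideas in the proof are borrowed. Reduction modulo a random prime
follows Koiran \cite{Koi}. Set lower bounds are due to Goldwasser and
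Sipser \cite{GS}; Guo, Saxena, and Sinhababu \cite{GSS} combined them with
point counting to put algebraic dependence in $\AM\cap\coAM$. The test for
torus orbits is known; see \cite{BDMWW}. Changing a conjugacy class one
prime at a time is familiar from the proof that the spectrum of a character
ring is connected \cite[Section 11.4]{Ser}.

\subsection{Organization of the paper}

The main theorems are stated in Section \ref{s13}. By Lang's theorem, the
points of an orbit that lie over a finite field have \emph{labels}, which
are elements of a coset of the component group of the stabilizer. In
Section \ref{s2} we prove that
\begin{equation}\label{st2}
\parbox[c]{0.8\textwidth}{if two labels differ by an element of a subgroup
of prime-power order that they normalize, then the equivalence of the
corresponding points has a short certificate.}
\end{equation}
In Section \ref{s3} we prove that
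\begin{equation}\label{st3}
\parbox[c]{0.8\textwidth}{any two labels are connected by polynomially many
such changes, made over field extensions of polynomial degree.}
\end{equation}
Together these statements give Theorem \ref{t2}. In Section \ref{s4} we show
that
\begin{equation}\label{st4}
\parbox[c]{0.8\textwidth}{an orbit of dimension $\delta$ has very nearly
$Q^\delta$ points over a large field $\F_Q$.}
\end{equation}
All of these points have certificates by Theorem \ref{t2}, so Merlin can
prove that two orbits are distinct by proving that their union is large.
This yields Theorem \ref{t1} in Section \ref{s5}. In Section \ref{s6} we
apply it to systems of tensors and obtain \eqref{main}.

\subsection{Main theorem}\label{s13}

\begin{definition}\label{d1}
An \emph{explicit group} $G$ is given by integers $n,d\ge2$ in unary, an
integer $\gamma$, an integer matrix $[\lambda_{ij}]$ of size $n\times r$,
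and a list of polynomials over $\Z$ of degree at most $d$ in the entries of
an $n\times n$ matrix, presented by division-free arithmetic circuits. We
require the following over every algebraically closed field $K$.
\begin{itemize}
\item The nonsingular matrices on which the polynomials vanish form a
connected group $G(K)$ of dimension $\gamma$.
\item The matrices
$\diag\bigl(\prod_jt_j^{\lambda_{1j}},\dots,\prod_jt_j^{\lambda_{nj}}\bigr)$
with $t_1,\dots,t_r\in K^*$ form a maximal torus $T(K)$ of $G(K)$.
\end{itemize}
\end{definition}

The group need not be reductive. The two requirements are a promise about
the input; for systems of tensors they hold automatically. A finite field
is given by its characteristic, in binary, and an irreducible polynomial. A
number field is given by the minimal polynomial of a primitive element.

\begin{theorem}\label{t1}
Let the input be an explicit group $G$, a field $E$, and vectors
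$x,y\in E^n$.
\begin{itemize}
\item[\rm(a)] For finite fields $E$, deciding whether
$y\in G(\overline E)x$ is in $\NP\cap\coAM$.
\item[\rm(b)] For number fields $E\subset\C$, deciding whether
$y\in G(\C)x$ is in $\AM\cap\coAM$.
\end{itemize}
\end{theorem}

The theorem rests on a structural result. Let $k=\overline{\F}_q$, and write
$G=G(k)$ and $T=T(k)$. We say that $z,z'\in k^n$ are \emph{joined over
$\F_Q$} if both lie in $\F_Q^n$ and
\[
z'=g_1tg_2z\qquad\text{for some }g_1,g_2\in G(\F_Q),\ t\in T.
\]
There is no restriction on the field that contains the entries of $t$.

\begin{theorem}\label{t2}
Let $G$ be an explicit group and put $m:=n^2\log_2d$. If $x,y\in\F_q^n$
and $y\in Gx$, then there is a sequence
\[
x=z_0,\ z_1,\ \dots,\ z_L=y,\qquad L\le18m^4,
\]
in which $z_{i-1}$ and $z_i$ are joined over $\F_{q^{e_i}}$ for some
$e_i\le d^3n^5m^2$.
\end{theorem}

\section{Proof of the statement \eqref{st2}}\label{s2}

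\subsection{Labels}

Let $p$ be the characteristic of $\F_q$. Fix $x\in\F_q^n$, let $O=Gx$ be
its orbit, and write $O(\F_Q):=O\cap\F_Q^n$. Let $H\subset G$ be the
stabilizer of $x$ and let $A:=H/H^\circ$ be its group of components. The
group $H$ is cut out in $\GL_n$ by equations of degree at most $d$. Hence
the B\'ezout inequality \cite{Hei} gives
\begin{equation}\label{bez}
|A|\le d^{\,n^2}=2^m.
\end{equation}

Let $F$ be the map that raises all entries to the $q$th power. We regard
$F$ as the generator of an infinite cyclic group. The semidirect product
$G\rtimes\langle F\rangle$, in which $FgF^{-1}=F(g)$, acts on $k^n$. If
$z=gx\in O(\F_{q^e})$, then $g^{-1}F^eg$ fixes $x$, and so it lies in
$HF^e$. We call its image in the coset
$AF^e\subset A\rtimes\langle F\rangle$ a \emph{label of $z$ over
$\F_{q^e}$}. Another choice of $g$ conjugates the label by an element of
$A$.

In the next lemma, (c) is immediate. The other statements are standard
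consequences of the Lang--Steinberg theorem \cite[Section 21]{MT}.

\begin{lemma}\label{lang}
Let $Q=q^e$.
\begin{itemize}
\item[\rm(a)] Every element of $AF^e$ is a label of a point of $O(\F_Q)$.
\item[\rm(b)] Two points of $O(\F_Q)$ are in the same $G(\F_Q)$-orbit if
and only if their labels are conjugate under $A$.
\item[\rm(c)] If $\varphi$ is a label of $z$ over $\F_Q$, then $\varphi^f$
is a label of $z$ over $\F_{Q^f}$.
\item[\rm(d)] If $z$ has label $\varphi$ over $\F_Q$ and stabilizer $H_z$,
then $|H_z(\F_Q)|=|C_A(\varphi)|\cdot|H_z^\circ(\F_Q)|$.
\end{itemize}
\end{lemma}

\begin{definition}
A \emph{move} replaces $\varphi\in A\rtimes\langle F\rangle$ by $u\varphi$,
where $u$ belongs to a subgroup $P\subset A$ of prime-power order that is
normalized by $\varphi$. We allow $P=1$.
\end{definition}

Moves are reversible, since $u\varphi$ also normalizes $P$. The precise form
of \eqref{st2} is the following theorem.

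\begin{theorem}\label{onemove}
If $z,z'\in O(\F_Q)$ have labels over $\F_Q$ that differ by a move, then
they are joined over $\F_{Q^f}$ for some $f\le d^3n^5m$.
\end{theorem}

\subsection{The lemmas that imply Theorem \ref{onemove}}

\begin{lemma}\label{pow}
Let $\varphi$ normalize an $\ell$-subgroup $P\subset A$, and let $u\in P$.
Let $b$ be the $\ell$-part of the order of the automorphism that $\varphi$
induces on $P$, and let $c$ be the exponent of $P$. Then $\varphi^{bc}$
and $(u\varphi)^{bc}$ are conjugate under $P$.
\end{lemma}

\begin{proof}
The element $\alpha:=\varphi^b$ induces on $P$ an automorphism $\bar\alpha$
of order prime to $\ell$, and $(u\varphi)^b=v\alpha$ with $v\in P$. In the
finite group $P\rtimes\langle\bar\alpha\rangle$, the $\ell'$-part of
$v\bar\alpha$ generates a complement to $P$. By the Schur--Zassenhaus
theorem, it is conjugate under $P$ to $\bar\alpha$. The $\ell$-part of
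$v\bar\alpha$ lies in $P$ and commutes with the $\ell'$-part. Hence
$v\alpha$ is conjugate under $P$ to $w\alpha$, where $w\in P$ commutes with
$\alpha$. Finally, $(w\alpha)^c=\alpha^c$.
\end{proof}

For $\ell\ne p$, the number $bc$ may be exponentially large. The next lemma
shows that a large extension of $\ell$-power degree is needed only for one
diagonal matrix.

\begin{lemma}\label{ell}
Let $\ell\ne p$ be a prime. If $z,z'\in\F_Q^n$ are in the same
$G(\F_{Q^{\ell^a}})$-orbit, then they are joined over $\F_{Q^f}$ for some
$f\le2n^2$.
\end{lemma}

\begin{proof}
If $\ell$ does not divide $|\GL_n(\F_Q)|$, put $j:=1$. Otherwise choose
$j\le n$ such that $\ell$ divides $Q^j-1$, taking $j=2$ if $\ell=2$. Put
$Q_1:=Q^j$, $R:=Q_1^{\ell^a}$, and $\widetilde G:=G(\F_R)$. Let
$\Gamma=\langle\Phi\rangle$ be the Galois group of $\F_R$ over $\F_{Q_1}$,
where $\Phi$ is the $Q_1$th power map. It has order $\ell^a$. The finite
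group $\widetilde G\rtimes\Gamma$ acts on $\F_R^n$.

\emph{Step 1: a good choice of the equivalence.}
Write $z'=gz$ with $g\in\widetilde G$. The stabilizer of $z$ in
$\widetilde G\rtimes\Gamma$ is $S\rtimes\Gamma$, where $S$ is its
stabilizer in $\widetilde G$. It contains the $\ell$-elements $\Phi$ and
$g^{-1}\Phi g$. Let $P_0\supset\Gamma$ be a Sylow $\ell$-subgroup of
$S\rtimes\Gamma$. Some element of $S\rtimes\Gamma$ conjugates
$g^{-1}\Phi g$ into $P_0$. Since $\Gamma\subset P_0$, it can be taken to be
an element $s\in S$. Replacing $g$ by $gs$, we keep $z'=gz$ and obtain
\[
\Phi,\ g^{-1}\Phi g\in P_0.
\]
Suppose that $\ell$ does not divide $|\GL_n(\F_Q)|$. Since $R\equiv Q$
modulo $\ell$, it does not divide $|\widetilde G|$ either. Then
$P_0=\Gamma$, so $g^{-1}\Phi g=\Phi$ and $g\in G(\F_Q)$, and we are done.
From now on, $R\equiv1$ modulo $\ell$, and modulo $4$ if $\ell=2$.

\emph{Step 2: conjugation into the normalizer of $T$.}
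Let $N$ and $C$ be the normalizer and the centralizer of $T$ in $G$, and
let $W=N/C$ be the Weyl group. The group $C$ is connected, and it is the
direct product of $T$ and a unipotent group. Since $T$ is split, $\Phi$
acts trivially on $W$. By Lang's theorem, $N(\F_R)$ maps onto $W$.
Therefore $(R-1)^{\dim T}|W|$ divides $|N(\F_R)|$.

The order formula \cite[Section 24]{MT}, applied to the quotient of $G$ by
its unipotent radical, gives
\[
|\widetilde G|=R^{\nu}\prod_{i=1}^{\dim T}(R^{d_i}-1),\qquad
\prod_id_i=|W|,
\]
for some integers $\nu,d_i$. By the congruence for $R$, the numbers
$R^{d_i}-1$ and $(R-1)d_i$ have the same $\ell$-part. Thus the index of
$N(\F_R)$ in $\widetilde G$ is prime to $\ell$. So $N(\F_R)\rtimes\Gamma$
contains a Sylow $\ell$-subgroup $P_1\supset\Gamma$ of
$\widetilde G\rtimes\Gamma$. As in Step 1, there is $h\in\widetilde G$ with
$hP_0h^{-1}\subset P_1$.

\emph{Step 3: descent to a small field.}
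The group $W$ acts faithfully on the character lattice of $T$, whose rank is
at most $n$. An integer matrix of order $\ell^i>1$ has size at least
$\ell^{i-1}(\ell-1)$. Hence the largest order $f_0$ of an $\ell$-element of
$W$ is at most $2n$. Put $\Psi:=\Phi^{f_0}$, which we also regard as the
$Q_1^{f_0}$th power map on $G$.

Let $v$ be either $h$ or $hg^{-1}$. Then $v\Phi v^{-1}\in P_1$, and so
\[
\tau:=(v\Phi v^{-1})^{f_0}\Phi^{-f_0}=v\,\Psi(v)^{-1}
\]
lies in $P_1$ and has trivial image in $W\times\Gamma$. Thus $\tau$ is an
$\ell$-element of $C$, and so $\tau\in T$. Choose $t\in T$ with
$t^{-1}\Psi(t)=\tau$. Then $\Psi(tv)=t\tau\cdot\tau^{-1}v=tv$.

We have found $t,t'\in T$ such that $th$ and $t'hg^{-1}$ lie in
$G(\F_{Q^{jf_0}})$. Since
\[
g=(t'hg^{-1})^{-1}\cdot t't^{-1}\cdot th,
\]
the lemma holds with $f=jf_0$.
\end{proof}

For $\ell=p$, the number $bc$ in Lemma \ref{pow} is always small.

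\begin{lemma}\label{uni}
Let $P\ne1$ be a $p$-subgroup of $A$. Then $p\le dn$, the exponent of $P$
is at most $pn$, and each automorphism of $P$ of $p$-power order has order
at most $p^2mn$.
\end{lemma}

\begin{proof}
The group $H\subset\GL_n(k)$ is locally finite. Hence $P$ is the image of
a finite $p$-subgroup $\widetilde P\subset H$. Take
$u\in\widetilde P\setminus H^\circ$; it is unipotent. Suppose that $p>dn$.
The entries of
\[
u^t:=\sum_{i<n}\binom ti(u-I_n)^i,\qquad t\in k,
\]
are polynomials in $t$ of degree less than $n$. Substituted in the equations
of $H$, they give polynomials of degree less than $p$ that vanish on
$\F_p$. So $u^t\in H$ for all $t\in k$, whence $u\in H^\circ$, a
contradiction.

Let $J$ be the augmentation ideal of $\F_pP$, and put
$D_i(P):=\{g\in P:g-1\in J^i\}$. By the formula of Jennings and Lazard
\cite[Chapter 11]{DDMS}, $D_i(P)$ is generated by the $p^s$th powers of the
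elements of the $j$th term of the lower central series, with $jp^s\ge i$.
Hence $D_i(\widetilde P)$ maps onto $D_i(P)$. The group $\widetilde P$ is
conjugate to a unitriangular group, so $D_n(\widetilde P)=1$ and
$D_n(P)=1$. Let $c$ be the least power of $p$ with $c\ge n$. Then $c\le pn$,
and $g^c-1=(g-1)^c\in J^n$ gives $g^c=1$ for all $g\in P$.

Let $\beta$ be an automorphism of $p$-power order. It is unipotent on
$J/J^2$, which is the Frattini quotient of $P$ and has dimension at most
$m$. So $\beta_1:=\beta^{p^s}$ is trivial on $J/J^2$ for some $p^s\le pm$.
Then $(\beta_1-1)J^i\subset J^{i+1}$ for all $i\ge1$. Since
$\beta_1^c-1=(\beta_1-1)^c$, we get $\beta_1^c(g)-g\in J^n$ for $g\in P$.
Thus $\beta_1^c(g)g^{-1}\in D_n(P)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{onemove}]
Let the labels be $\varphi$ and $u\varphi$, where $u$ lies in an
$\ell$-group $P$ normalized by $\varphi$. If $P=1$, use Lemma
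\ref{lang}(b). Otherwise, by Lemmas \ref{pow} and \ref{lang}(b,c), the
points $z$ and $z'$ are in the same $G(\F_{Q^{bc}})$-orbit, and $bc$ is a
power of $\ell$. If $\ell\ne p$, apply Lemma \ref{ell}. If $\ell=p$, then
$bc\le p^3mn^2\le d^3n^5m$ by Lemma \ref{uni}.
\end{proof}

\section{Proof of the statement \eqref{st3}}\label{s3}

This section uses only that $A$ is a normal subgroup of order at most $2^m$
in $A\rtimes\langle F\rangle$. We say that $\varphi,\varphi'\in AF$ are
\emph{linked} if, for some positive integer $e\le m$, the elements
$\varphi^e$ and $\varphi'^{\,e}$ are connected by at most $2m(2m+1)$
moves. The precise form of \eqref{st3} is the following theorem.

\begin{theorem}\label{chain}
Any two elements of $AF$ are connected by a sequence of at most $2m^2+1$
links.
\end{theorem}

\subsection{Nilpotent subgroups and simple factors}

\begin{lemma}\label{nil}
Let $M\subset K$ be subgroups of $A$ that are normalized by
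$\varphi\in A\rtimes\langle F\rangle$, where $M$ is nilpotent and normal
in $K$.
\begin{itemize}
\item[\rm(a)] Each element of $M\varphi$ is connected with $\varphi$ by at
most $m$ moves.
\item[\rm(b)] If $u\in K$ and $uM$ lies in a subgroup of $K/M$ of
prime-power order that is normalized by $\varphi$, then $u\varphi$ is
connected with $\varphi$ by at most $2m+1$ moves.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The group $M$ is the direct product of at most $m$ Sylow subgroups, and
each is normalized by every element of $M\varphi$. Make one move in each of
them.

(b) Let the subgroup be an $\ell$-group. Its preimage in $K$ has the form
$MP$, where $P$ is a Sylow $\ell$-subgroup of the preimage. Since
$\varphi P\varphi^{-1}$ is another such Sylow subgroup, some
$\psi\in M\varphi$ normalizes $P$. Choose $v\in P$ with $vM=uM$. By (a), we
pass from $\varphi$ to $\psi$. One move gives $v\psi\in Mu\varphi$. By (a)
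again, we pass to $u\varphi$.
\end{proof}

We need one consequence of the classification of finite simple groups:
\begin{equation}\label{out}
|\Out S|\le\log_2|S|\quad\text{for every nonabelian finite simple group $S$;}
\end{equation}
see \cite{Koh}. Any bound polynomial in $\log|S|$ would serve as well.

\begin{lemma}\label{soc}
Let $M$ and $K$ be as in Lemma \ref{nil}, let $\varphi\in AF$, and let
$K/M$ be a nontrivial direct product of isomorphic simple groups. Then each
$\varphi'\in K\varphi$ is connected with $\varphi$ by at most $m$ links.
\end{lemma}

\begin{proof}
If $K/M$ is abelian, then Lemma \ref{nil}(b) gives a single link with $e=1$.
Let the simple factors be nonabelian. All elements of $K\varphi$ permute
them in the same way. Let $K_1,\dots,K_s$ be the preimages in $K$ of the
products of the factors in the cycles of this permutation. Then $s\le m$
and $\varphi'=u_s\cdots u_1\varphi$ with $u_i\in K_i$. We apply
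$u_1,\dots,u_s$ in turn. Thus it suffices to show that $\varphi$ and
$\varphi'$ are linked when there is only one cycle.

Let the cycle consist of $t$ copies of $S$, and put $e:=t\,|\Out S|$. By
\eqref{out}, $e\le\log_2|K/M|\le m$. The element $\varphi^t$ normalizes
each factor, and so $\varphi^e$ induces an inner automorphism of $K/M$.
Hence the coset $K\varphi^e$, which also contains $\varphi'^{\,e}$, contains
an element $\psi$ that centralizes $K/M$.

Let $g\in K$. Write $gM$ as a product of at most $m$ of its own powers,
each of prime-power order. Multiply $\psi$ by these factors one at a time.
At each stage the current element centralizes the next factor, so Lemma
\ref{nil}(b) applies. Choosing the last representative suitably, we pass
from $\psi$ to $g\psi$ in at most $m(2m+1)$ moves. This holds for both
$g\psi=\varphi^e$ and $g\psi=\varphi'^{\,e}$.
\end{proof}

\subsection{Proofs of Theorems \ref{chain} and \ref{t2}}

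\begin{proof}[Proof of Theorem \ref{chain}]
We prove the following by induction on the order of a subgroup $B\subset A$:
if $\varphi\in AF$ normalizes $B$ and $\varphi'\in B\varphi$, then
$\varphi$ and $\varphi'$ are connected by at most $2m\log_2|B|+1$ links.
The theorem is the case $B=A$.

If $B$ is nilpotent, use Lemma \ref{nil}(a). Otherwise let $M$ be the
Fitting subgroup of $B$, and let $K/M$ be a minimal nontrivial
characteristic subgroup of $B/M$. It is a direct product of isomorphic
simple groups. Both $\varphi$ and $\varphi'$ normalize $M$ and $K$.

The normal subgroup $K$ of $B$ is not nilpotent, since it is larger than
$M$. So it has a Sylow subgroup $P$ that is not normal, and
$B_1:=N_B(P)$ is a proper subgroup of $B$. By Sylow's theorem, there are
$\psi\in K\varphi$ and $\psi'\in K\varphi'$ that normalize $P$. By Lemma
\ref{soc}, at most $m$ links connect $\varphi$ with $\psi$, and at most $m$
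connect $\varphi'$ with $\psi'$. Now $\psi$ normalizes $B_1$, and
$\psi'\psi^{-1}\in B_1$. Since $|B_1|\le|B|/2$, the induction hypothesis
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Take labels of $x$ and $y$ over $\F_q$, and connect them by Theorem
\ref{chain}. By Lemma \ref{lang}(a), each intermediate element of $AF$ is a
label of a point of $O(\F_q)$. Let $z,z'$ be two consecutive points, with
linked labels $\varphi,\varphi'$. Their labels $\varphi^e,\varphi'^{\,e}$
over $\F_{q^e}$, where $e\le m$, are connected by at most $2m(2m+1)$ moves.
Each element of $AF^e$ along the way is a label of a point of
$O(\F_{q^e})$. Theorem \ref{onemove} joins consecutive points over an
extension of $\F_q$ of degree at most $d^3n^5m^2$. The total number of steps
is at most $(2m^2+1)\cdot2m(2m+1)\le18m^4$.
\end{proof}

\section{Proof of the statement \eqref{st4}}\label{s4}

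We use the following estimate \cite[Lemma 3.5]{Nor}: each connected linear
algebraic group $B$ over $\F_Q$ satisfies
\begin{equation}\label{nori}
(Q-1)^{\dim B}\le|B(\F_Q)|\le(Q+1)^{\dim B}.
\end{equation}

\begin{lemma}\label{count}
Let $Q=q^e\ge1000\,n^22^m$ and $h=\dim H$. Then
\begin{align*}
0.99\,Q^{\gamma-h}&\le|O(\F_Q)|\le1.01\,Q^{\gamma-h},\\
0.99\,Q^h&\le|H(\F_Q)|\le0.01\,Q^{h+1}.
\end{align*}
\end{lemma}

\begin{proof}
For each $\varphi\in AF^e$, choose a point $z(\varphi)\in O(\F_Q)$ with
this label. The class of $\varphi$ under $A$ has $|A|/|C_A(\varphi)|$
elements. Summing the sizes of the $G(\F_Q)$-orbits and using Lemma
\ref{lang}(b,d), we get
\[
|O(\F_Q)|=\frac1{|A|}\sum_{\varphi\in AF^e}
\frac{|G(\F_Q)|}{|H^\circ_{z(\varphi)}(\F_Q)|}.
\]
Since $h\le\gamma\le n^2$, each term is between $0.99\,Q^{\gamma-h}$ and
$1.01\,Q^{\gamma-h}$ by \eqref{nori}. The second line follows from
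\eqref{nori}, \eqref{bez}, and
$|H^\circ(\F_Q)|\le|H(\F_Q)|\le|A|\cdot|H^\circ(\F_Q)|$.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s5}

\subsection{Certificates of equivalence in positive characteristic}
\label{s51}

\begin{lemma}\label{tor}
Given vectors $w,w'$ over a finite subfield of $k$, one can decide in
polynomial time whether $w'\in Tw$.
\end{lemma}

\begin{proof}
The vectors must have the same support $I$. Let $\mathcal L$ be the lattice
of all $a\in\Z^I$ with $\sum_{i\in I}a_i\lambda_{ij}=0$ for every $j$. Since
the group $k^*$ is divisible, $w'\in Tw$ if and only if
\[
\prod_{i\in I}(w'_i/w_i)^{a_i}=1\qquad\text{for all }a\in\mathcal L.
\]
Compute a basis of $\mathcal L$ in polynomial time \cite{KB}, and check
these equalities for the basis by repeated squaring.
\end{proof}

Let $x,y\in\F_q^n$. A certificate for $y\in Gx$ is a sequence from Theorem
\ref{t2}. For the $i$th step it lists an extension $E_i$ of $\F_q$ of degree
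$e_i$, the vectors $z_{i-1},z_i\in E_i^n$, and the matrices
$g_1,g_2\in G(E_i)$. The matrix $t$ is not listed. The verifier checks that
$g_1$ and $g_2$ are nonsingular and satisfy the equations of $G$, and checks
by Lemma \ref{tor} that $g_1^{-1}z_i\in Tg_2z_{i-1}$.

For each $i<L$, the certificate also gives $\F_q$-embeddings of $E_i$ and
$E_{i+1}$ in a field of degree at most $e_ie_{i+1}$, under which the two
copies of $z_i$ coincide. No field containing all the $E_i$ is needed.
Indeed, $Gx$ is stable under the Galois group of $k$ over $\F_q$, so the
membership $z_i\in Gx$ does not depend on the $\F_q$-embedding of $E_i$ in
$k$. It follows by induction on $i$ that each accepted certificate proves
$y\in Gx$. The certificate has polynomial size, and so the problem in
Theorem \ref{t1}(a) is in $\NP$.

\subsection{Proofs of inequivalence in positive characteristic}
\label{s52}

We use the protocol of Goldwasser and Sipser \cite{GS}. Let $S$ be a set of
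strings of polynomial length whose membership problem is in $\NP$, and let
$s$ be a number. There is a constant-round public-coin protocol that, with
exponentially small error, accepts if $|S|\ge s$ and rejects if
$|S|\le2s/3$.

Let $Q$ be the least power of $q$ with $Q\ge1000\,n^22^m$. Then $\log Q$ is
polynomial in the input size. Merlin supplies the field $\F_Q$, one of the
two vectors $x,y$, and an integer $h$ with $0\le h\le\gamma$. Let $H$ be
the stabilizer of the chosen vector. Merlin then proves the two bounds
\begin{equation}\label{claims}
|H(\F_Q)|\ge0.99\,Q^h,\qquad
|(Gx\cup Gy)\cap\F_Q^n|\ge1.98\,Q^{\gamma-h}.
\end{equation}
Membership in the first set is decidable in polynomial time. Membership in
the second is in $\NP$ by Section \ref{s51}, applied over $\F_Q$.

Suppose that $Gx\ne Gy$. Merlin chooses a vector whose stabilizer has the
larger dimension, and takes this dimension as $h$. The orbits are disjoint
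and have dimensions at least $\gamma-h$. So both bounds in \eqref{claims}
hold by Lemma \ref{count}.

Suppose that $Gx=Gy$. If $h>\dim H$, then the first set has at most
$0.01\,Q^h$ elements. If $h\le\dim H$, then the second set has at most
$1.01\,Q^{\gamma-h}$ elements. In either case Arthur rejects with high
probability. This proves Theorem \ref{t1}(a).

\subsection{Reduction modulo a prime}

\begin{lemma}\label{modp}
Consider $s$ polynomials over $\Z$ in $v$ variables, of degree at most
$D\ge2$ and with coefficients of at most $\eta$ bits. For all but
$(\eta+\log s+1)D^{O(v)}$ primes $p$, they have a common zero over $\C$ if
and only if they have one over $\overline{\F}_p$.
\end{lemma}

\begin{proof}
Suppose that the set of complex zeros is finite. By
\cite[Theorem 2.1]{DOSS}, there is a positive integer $a$ with
$\log a\le(\eta+\log s+1)D^{O(v)}$ such that the number of zeros over
$\overline{\F}_p$ equals the number of complex zeros whenever $p\nmid a$.
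When there are no zeros, this is the arithmetic Nullstellensatz \cite{KPS}.

If the zero set is infinite, then it contains an irreducible curve of degree
at most $D^v$. Some coordinate $X_i$ is nonconstant on this curve. It omits
at most $D^v$ values, since each omitted value is attained on a branch at
infinity. So we can add an equation $X_i=c$ with an integer
$0\le c\le D^v$ and keep the system solvable. After at most $v$ additions,
the zero set is finite and nonempty, and the first case applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}(b)]
Let $E=\Q(\theta)$. After scaling $\theta$, its minimal polynomial $f$ is
monic over $\Z$. After multiplying $x$ and $y$ by a common integer, they are
the values $x(\theta),y(\theta)$ of vectors over $\Z[X]$. In the unknowns
$X$, $w$, and the entries of a matrix $g$, consider the equations of $G$
together with
\begin{equation}\label{sys}
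f(X)=0,\qquad w\det g=1,\qquad g\,x(X)=y(X).
\end{equation}
The roots of $f$ are conjugate under automorphisms of $\C$, and $G$ is
defined over $\Z$. Hence this system is solvable over $\C$ if and only if
$y\in G(\C)x$.

The number of variables and the degrees are polynomial in the input size
$\sigma$, and the coefficients have at most $2^{\sigma^{O(1)}}$ bits. By
Lemma \ref{modp}, there are at most $2^{\sigma^{O(1)}}$ exceptional primes.
Arthur picks a random prime $p$ with a sufficiently large polynomial number
of bits. With high probability it is not exceptional. The system
\eqref{sys} is never expanded; it serves only to bound this probability.

Merlin supplies the factorization of $f$ modulo $p$ into irreducible
polynomials, which Arthur checks. Each factor gives a finite field and two
vectors over it, that is, an instance of Theorem \ref{t1}(a). The system is
solvable over $\overline{\F}_p$ if and only if one of these instances has a
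positive answer. To prove $y\in G(\C)x$, Merlin gives a certificate for one
instance. To prove $y\notin G(\C)x$, he runs the protocol of Section
\ref{s52} for all the instances in parallel. Both protocols have a constant
number of rounds and public coins.
\end{proof}

\section{Systems of tensors}\label{s6}

Following \cite{FGS}, a system of tensors consists of spaces
$V_1,\dots,V_r$ and finitely many tensors, each in a specified tensor
product of some of these spaces and their duals. We allow tensors of all
orders, given by their full arrays. The dimensions and the shape of the
system are part of the input. The next corollary contains \eqref{main}.

\begin{corollary}\label{c1}
Each of the following problems is in $\AM\cap\coAM$ over $\C$, and in
$\NP\cap\coAM$ over the algebraic closure of a finite field:
\begin{itemize}
\item[\rm(a)] isomorphism of systems of tensors, in particular equivalence
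of arrays and isomorphism of finite-dimensional algebras;
\item[\rm(b)] linear equivalence of forms given by all their coefficients.
\end{itemize}
The same holds if some of the transforming matrices must have determinant
$1$.
\end{corollary}

\begin{proof}
Let $\rho(S_1,\dots,S_r)$ be the matrix by which a change of bases acts on
the space of all systems of the given shape. It is a direct sum of Kronecker
products of the matrices $S_i$ and $S_i':=(S_i^{-1})^{\mathsf T}$. In (b),
it is a symmetric power instead. Let $G$ consist of the matrices
\[
S_1\oplus\dots\oplus S_r\oplus S_1'\oplus\dots\oplus S_r'
\oplus\rho(S_1,\dots,S_r).
\]
This group is defined by the vanishing of the off-diagonal blocks, the
equations $S_i^{\mathsf T}S_i'=I$, the formulas for the entries of $\rho$,
and the required equations $\det S_i=1$. All of them have polynomial degree
and division-free circuits of polynomial size. The group is isomorphic to a
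product of general and special linear groups. Its elements with diagonal
$S_i$ are diagonal and form a maximal torus. So $G$ is an explicit group,
whose data are computable in polynomial time. Pad the two systems with zeros
and apply Theorem \ref{t1}.
\end{proof}

Equivalence under compact groups reduces to Corollary \ref{c1} by the polar
decomposition; compare \cite{CGQTZ}. We include the argument.

\begin{corollary}\label{c2}
Equivalence of arrays over $\Q(i)$ under unitary matrices is in
$\AM\cap\coAM$. So is equivalence of arrays over $\Q$ under real orthogonal
matrices.
\end{corollary}

\begin{proof}
For $g=(S_1,\dots,S_r)$, let $\rho(g)=S_1\otimes\dots\otimes S_r$. We claim
that $x$ and $y$ are unitarily equivalent if and only if, for some tuple $g$
of nonsingular complex matrices,
\begin{equation}\label{lu}
\rho(g)x=y,\qquad(\rho(g)^{-1})^{\mathsf T}\bar x=\bar y.
\end{equation}
This is an isomorphism problem for systems of two tensors. A unitary
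equivalence satisfies \eqref{lu}. Conversely, \eqref{lu} implies
$\rho(g^*g)x=x$. Put $s:=(g^*g)^{1/2}$. Then $\rho(s)$ is the positive
square root of $\rho(g^*g)$, and so it fixes $x$. Thus $gs^{-1}$ is a
unitary equivalence.

For real arrays, add to each system the standard bilinear form on each
space. An isomorphism $g$ of these systems consists of complex orthogonal
matrices, and so it satisfies \eqref{lu}. The matrices in $s$ are complex
orthogonal as well. Hence those in $gs^{-1}$ are both unitary and orthogonal,
and so they are real.
\end{proof}

\begin{remark}
The problems in Corollaries \ref{c1} and \ref{c2} involve no promise. Hence
none of them is $\NP$-hard, even under Turing reductions, unless the
polynomial hierarchy collapses \cite{BHZ}. Under the same proviso, none is
complete for the existential theory of $\C$ or of $\mathbb R$. Replacing
$\coAM$ by $\mathsf{coNP}$ in \eqref{main} would put graph isomorphism in
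$\mathsf{coNP}$, which is not known.
\end{remark}

\end{document}
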